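\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
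\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Breather solutions in periodic media]{Existence of breather solutions to Maxwell equations with instantaneous nonlinearity in periodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35Q61, 35B10; Secondary: 35L72, 47H11, 78A60}
\keywords{Maxwell equations, Kerr nonlinearity, periodic media, polychromatic breathers, gap solitons, mod 2 degree}

\begin{abstract}
We study linearly polarized solutions of Maxwell's equations in a periodically layered dielectric with an instantaneous Kerr law. This problem is quasilinear and hyperbolic. For every nonzero periodic Kerr coefficient of bounded variation, in particular for a constant of either sign, we prove that a dense set of periodic refractive indices supports exact gap solitons. These solutions are real-valued, periodic and smooth in time, and rapidly decaying in space, and all their harmonics lie in spectral gaps. The indices belong to $H^s$ for every $s<3/2$. This is optimal: the indices that support a gap soliton form a meagre set which does not meet $H^{3/2}$. The construction works for every real analytic nonlinearity, and it also gives localized time-periodic solutions without shocks for the compressible Euler equations with periodic entropy. The proof uses the phases of the Fourier coefficients of the medium as unknowns and combines an energy estimate in the spatial variable with a mod 2 degree.
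\end{abstract}

\maketitle

\section{Introduction and exemplary results}

This paper constructs breathers, that is, real-valued, time-periodic and spatially localized solutions, for Maxwell's equations in media whose linear and nonlinear coefficients are both periodic. Such a medium has no core that could guide the light, so localization can only come from the nonlinearity. We describe the model first, then earlier work, and then our results.

In units where the vacuum constants equal $1$, the equations read
\begin{equation}\label{eq:maxwell}
\nabla\cdot\mathbf D=0,\qquad \nabla\cdot\mathbf B=0,\qquad \nabla\times\mathbf E=-\mathbf B_t,\qquad \nabla\times\mathbf H=\mathbf D_t .
\end{equation}
The material is nonmagnetic, depends only on the first coordinate of $(x,x_2,x_3)$, and obeys the instantaneous Kerr law:
\begin{equation}\label{eq:material}
\mathbf B=\mathbf H,\qquad \mathbf D=(1+\chi_1(x))\mathbf E+\chi_3(x)|\mathbf E|^2\mathbf E .
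\end{equation}
Let $\mathbf E=(0,0,E)^\top$ and $\mathbf B=(E/c,-H,0)^\top$, where $E$ and $H$ are evaluated at $(x,t-x_2/c)$. The value $c=\infty$ gives standing waves, and finite $c$ gives waves that travel along the layers. With $n^2=1+\chi_1-c^{-2}$, the full system \eqref{eq:maxwell}, \eqref{eq:material} is equivalent to
\begin{equation}\label{eq:kerr}
E_x=-H_t,\qquad H_x=-\bigl(n(x)^2E+\chi_3(x)E^3\bigr)_t .
\end{equation}
We consider $n>0$, so that \eqref{eq:kerr} is strictly hyperbolic for small fields. If the coefficients are constant, then small localized data develop shocks \cite{KM}.

For periodic $n$, Chen and Mills \cite{CM} predicted localized states with frequency in a spectral gap. The theory of these gap solitons was developed in \cite{AW}, among others, and they were observed in fiber gratings \cite{ESSKS}. That theory keeps a single harmonic. It is exact for circularly polarized standing waves, and it has been justified on long finite time intervals for materials with dispersion \cite{GWH}. In \eqref{eq:kerr}, however, a wave generates all its odd harmonics, and they are phase matched. Simpson and Weinstein \cite{SW} found numerically that localized structures then carry trains of shocks. Pelinovsky, Simpson and Weinstein \cite{PSW} studied an infinite system of envelope equations and gave evidence for polychromatic gap solitons. Whether \eqref{eq:kerr} itself has such solutions was left open.

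Exact polychromatic breathers are known in several neighboring situations. For semilinear wave equations with tailored periodic coefficients they were constructed by Blank, Chirilus-Bruckner, Lescarret and Schneider \cite{BCLS}, and by variational methods in \cite{HR,HOR}. For Maxwell's equations with a retarded nonlinearity, which is smoothing in time, see \cite{OR2,O}. For the instantaneous law, the papers \cite{KR,BIR} treat coefficients containing delta distributions. Kohler and Reichel \cite{KR} also give one example with separated variables and nonperiodic coefficients, and they state that the case of bounded coefficients is open in general. The closest result, and our starting point, is that of Ohrem and Reichel \cite{OR}. They obtain weak traveling breathers with bounded coefficients when the nonlinearity is defocusing and supported in a bounded core on which $n^2\le0$. Thus their equation is elliptic wherever it is nonlinear. We know of no earlier breather for \eqref{eq:kerr} with periodic coefficients and $n>0$.

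\subsection{Examples of our results}
Fix a period $P>0$, and let $\cM$ be the set of positive continuous $P$-periodic functions with the topology of uniform convergence. For $n\in\cM$ let $\Delta_n(\xi)$ be the trace of the monodromy matrix of $\phi''+\xi^2n^2\phi=0$. We say that $\xi>0$ \emph{lies in a gap} if $|\Delta_n(\xi)|>2$. This means that $\xi^2$ is not in the spectrum of $-n^{-2}\partial_x^2$.

\begin{definition}\label{def:breather}
A \emph{breather} of frequency $\omega>0$ is a real-valued pair $(E,H)\neq0$ which is $2\pi/\omega$-periodic in $t$ and solves the equations almost everywhere, such that every derivative $\partial_t^j(E,H)$, $j\ge0$, is Lipschitz continuous and decays faster than any power of $|x|$, uniformly in $t$. It is a \emph{gap soliton} if all odd multiples of $\omega$ lie in gaps.
\end{definition}

A breather has finite energy per unit area of the layers. If $\chi_3$ is continuous, then $E\in C^2$ and Maxwell's equations hold pointwise.

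\begin{theorem}\label{thm:dense}
Let $\chi_3$ be $P$-periodic, locally of bounded variation, and not zero almost everywhere. Let $\mathcal S$ be the set of $n\in\cM$ for which \eqref{eq:kerr} has a gap soliton.
\begin{itemize}
\item[(i)] The set $\mathcal S\cap\bigcap_{s<3/2}H^s_\loc(\R)$ is dense in $\cM$. This remains true if the solitons are required to have amplitude below any given positive bound.
\item[(ii)] The set $\mathcal S$ is meagre in $\cM$, and $\mathcal S\cap H^{3/2}_\loc(\R)=\emptyset$.
\end{itemize}
\end{theorem}

The solutions have the shape predicted in optics. In the next theorem the medium is a uniform Bragg grating, up to a correction of relative size $1/N$.

\begin{theorem}\label{thm:bragg}
Let $\chi_3\equiv\sigma\in\{1,-1\}$ and $\mu>0$. For all large integers $N$ and all integers $\omega\ge N^4$ there are a $\pi$-periodic index $n$ and a gap soliton of \eqref{eq:kerr} such that, with $M=\omega-\sigma N$ and $y=\int_0^xn$,
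\begin{align*}
n(x)&=1-\frac{2\sigma N}{\omega}\cos(2My)+O(\omega^{-1}),\\
E(x,t)&=\frac{4\sqrt2\,\mu}{3\sqrt{N\omega}}\Bigl(\sech(\mu y)\cos(My)\cos(\omega t)+o(1)\Bigr)
\end{align*}
as $N\to\infty$, uniformly in $x$, $t$ and $\omega$.
\end{theorem}

Our last example has a quadratic nonlinearity. Consider a polytropic gas with adiabatic exponent $\varkappa>1$, specific volume $\mathsf v$, velocity $\mathsf u$, pressure $\mathsf p$ and entropy $S$. In Lagrangian coordinates its continuous flows satisfy
\begin{equation}\label{eq:euler}
\mathsf v_t=\mathsf u_x,\qquad \mathsf u_t=-\mathsf p_x,\qquad \mathsf p=\ee^{S(x)}\mathsf v^{-\varkappa}.
\end{equation}
Solutions that are periodic in both space and time are the subject of \cite{TY}. Computations for long waves \cite{LY,KeRu} suggest that a periodic background can keep localized disturbances from breaking and from decaying. We obtain exact solutions with these properties, at high frequency.

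\begin{theorem}\label{thm:euler}
For a dense set of continuous $P$-periodic entropy profiles $S$, system \eqref{eq:euler} has a nonstationary time-periodic solution on $\R\times\R$ such that $\mathsf p-1$ and $\mathsf u$ are of class $C^1$ and decay faster than any power of $|x|$.
\end{theorem}

\subsection{Discussion of the examples}
We treat $x$ as the evolution variable. The medium consists of a main grating, which creates the soliton, and one weak grating for each higher harmonic. The $k$th weak grating opens a gap in which solutions grow or decay at a rate of order $1/k$. If one fixes the medium and imposes decay at both ends, one has to invert an operator which is a perturbation of higher order of the linear one, because the nonlinearity bends the characteristics.

We avoid this inversion. We require the higher harmonics to decay at $-\infty$ faster than any linear wave of their frequency. They then solve a hyperbolic Cauchy problem with zero data at $-\infty$, and can be controlled by an energy estimate. This leaves one real condition per harmonic at $+\infty$, and we use the phase $\theta_k$ of the $k$th grating to satisfy it. When $\theta_k$ goes once around the circle, the stable direction of the $k$th harmonic turns by $\pi$. So the $k$th condition asks for a zero of a section of a M\"obius band. A mod 2 degree shows that all these conditions can be met at once.

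The method has limits. The phases are not explicit, and one period of the medium contains many wavelengths. Thus we do not treat a prescribed medium, such as the array of delta functions in \cite{PSW}. Theorem~\ref{thm:dense}(ii) shows that some tuning is unavoidable for gap solitons, but it says nothing about breathers with harmonics inside the spectrum. We do not study stability.

Several ingredients have predecessors. Spatial dynamics in a tailored medium is used in \cite{BCLS}; see \cite{CW} for the related inverse spectral problem. Choosing the phase of a resonant perturbation so that a given linear solution decays is a feature of constructions of Wigner--von Neumann type \cite{Si}. The scalar unknown $u$ of Section~\ref{sec:reduction} follows \cite{TY}, and energies with a decreasing Sobolev exponent appear in \cite{CL}.

\subsection{Outline of paper}
Section~\ref{sec:main} states the general results. Section~\ref{sec:reduction} brings each harmonic into a normal form. Section~\ref{sec:galerkin} contains the main work: it solves the problem with finitely many harmonics, with estimates that do not depend on their number. We pass to the limit in Section~\ref{sec:proof} and prove optimality in Section~\ref{sec:optimal}. Appendix~\ref{app:nonlinearity} contains estimates for the nonlinearity, and Appendix~\ref{app:examples} verifies the examples.

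\section{Main results}\label{sec:main}

We consider the more general system
\begin{equation}\label{eq:general}
E_x=-H_t,\qquad H_x=-\bigl(n^2E+\chi\,n^\ell F(E)\bigr)_t
\end{equation}
for indices $n$ close to a background $n_0$. The Kerr law corresponds to $\ell=0$, $F(E)=E^3$. We assume the following.
\begin{itemize}
\item[(A1)] $\ell\in\R$, and $F(E)=\sum_{j\ge d}F_jE^j$ is real analytic near $0$, with $d\ge2$ and $F_d=1$.
\item[(A2)] $\chi$ and $n_0$ are $P$-periodic, $\chi$ is locally of bounded variation, $n_0$ is smooth and positive, and $\int_0^Pn_0\dd x=\pi$.
\end{itemize}
The last condition can always be arranged by scaling $x$ and $t$ by the same factor.

For $n\in\cM\cap H^1_\loc$ with $\int_0^Pn\dd x=\pi$ we define the optical length $y$ and the functions $\tilde n$, $p$ by
\begin{equation}\label{eq:optical}
y(x)=\int_0^xn,\qquad \tilde n(y(x))=n(x),\qquad p=\frac{\tilde n'}{2\tilde n}.
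\end{equation}
Then $p\in L^2_\loc$ is $\pi$-periodic with mean zero. Conversely, every such $p$ comes from exactly one such index $n=n[p]$. Indeed, $\tilde n$ is the multiple of $\exp(2\int_0^yp)$ with $\int_0^\pi\tilde n^{-1}\dd y=P$, and $x(y)=\int_0^y\tilde n^{-1}$. Let $y_0(x)$ and $p_0$ correspond to $n_0$, and define the $\pi$-periodic function $\Gamma$ by
\[
\Gamma(y_0(x))=\chi(x)\,n_0(x)^{\ell-(d+3)/2}.
\]

The leading part of our breathers consists of $J$ harmonics, which we call carriers. For $a\in\R^J$ and $1\le k\le J$ let
\[
Q_k(a,\phi)=\frac{k^2}{2\pi}\int_0^{2\pi}\Bigl(\sum_{j=1}^Ja_j\cos j\phi\,\cos j\tau\Bigr)^d\cos k\phi\,\cos k\tau\dd\tau ,
\]
and let $Q_k(a)$ be the mean of $Q_k(a,\phi)$ over $\phi\in[0,2\pi]$. The envelope system is the stationary nonlinear Schr\"odinger system
\begin{equation}\label{eq:envelope}
-A_k''+V_k(y)A_k=\sigma\,\Gamma(y)\,Q_k(A),\qquad k=1,\dots,J .
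\end{equation}
For the Kerr law one may take $J=1$, and then $Q_1(a)=\frac9{64}a^3$.
\begin{itemize}
\item[(A3)] $J\ge1$, $\sigma\in\{1,-1\}$, and each $V_k$ is a real $\pi$-periodic trigonometric polynomial such that $0$ is not in the spectrum of $-\partial_y^2+V_k$ on $L^2(\R)$.
\item[(A4)] $A\in H^2(\R;\R^J)\setminus\{0\}$ solves \eqref{eq:envelope}, and the linearization of \eqref{eq:envelope} at $A$ has trivial kernel in $H^2$.
\end{itemize}

We now define the media. Let $N$ and $\omega\ge N^4$ be large integers, let $\nu\in(0,1)$, and let $\theta_k\in\T=\R/2\pi\Z$ for $k>J$. Put $M=\omega-\sigma N$ and
\begin{equation}\label{eq:p}
p=p_0+2\Re\sum_{k\ge1}\eta_k\,\ee^{-2\ii M_ky},\qquad
(M_k,\eta_k)=\begin{cases}
\Bigl(kM,\ \ii\sigma\bigl(kN+\frac{V_k(y)}{2kN}\bigr)\Bigr),&k\le J,\\[2mm]
\Bigl(k\omega,\ \frac\nu k\,\ee^{\ii\theta_k}\Bigr),&k>J .
\end{cases}
\end{equation}
For large $N$ this function has mean zero.

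\begin{theorem}\label{thm:main}
Assume \textup{(A1)--(A4)}. There is $\nu>0$ with the following property. For all sufficiently large integers $N$ and all integers $\omega\ge N^4$ there are phases $(\theta_k)_{k>J}$ such that \eqref{eq:general} with $n=n[p]$ has a breather of frequency $\omega$. Moreover:
\begin{itemize}
\item[(a)] Every multiple $k\omega$, $k\ge1$, lies in a gap.
\item[(b)] $n\in H^s_\loc$ for all $s<3/2$, and $\|n-n_0\|_{C^\alpha}\le C_\alpha N\omega^{\alpha-1}$ for $0\le\alpha<1$.
\item[(c)] With $\eps=(4N\omega)^{-1/(d-1)}$ and $y=y(x)$ we have
\[
E(x,t)=\frac{\eps}{\sqrt{n(x)}}\Bigl(\sum_{k=1}^JA_k(y)\cos(kMy)\cos(k\omega t)+o(1)\Bigr)
\]
as $N\to\infty$, uniformly in $x$, $t$ and $\omega$.
\end{itemize}
\end{theorem}

Assumptions (A3) and (A4) do not restrict the material.

\begin{proposition}\label{prop:envelope}
If \textup{(A1)}, \textup{(A2)} hold and $\chi$ is not zero almost everywhere, then there are $J\le2$, $\sigma$, $V_k$ and $A$ that satisfy \textup{(A3)}, \textup{(A4)}.
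\end{proposition}

Optimality follows from a statement about the linear problem.

\begin{theorem}\label{thm:optimal}
Let $n\in\cM\cap H^{3/2}_\loc$ be nonconstant and $\omega>0$. Then $|\Delta_n(k\omega)|<2$ for infinitely many odd $k$. Moreover, the set of $n\in\cM$ for which some $\omega>0$ has all its odd multiples in gaps is meagre.
\end{theorem}

\section{Reduction to a normal form}\label{sec:reduction}

In this section and the next we assume (A1)--(A4) and fix an integer $K\ge N$. We cut off the sum in \eqref{eq:p} at $k=K$, and we replace $\chi$ by its mollification at scale $1/K$. We keep the names $p$, $n$, $\chi$. All coefficients are then smooth in $y$ and in $\theta\in\T^{K-J}$.

Constants $C$, and lower bounds on $N$, depend only on the data in (A1)--(A4). In particular they are independent of $N$, $\omega$, $K$, $\theta$ and the homotopy parameter $\lambda$ introduced later. Constants $C_s$ may also depend on $s$, in a locally bounded way. The lower bound on $N$ never depends on $s$. The symbol $o(1)$ refers to $N\to\infty$ and is uniform in all other parameters. From \eqref{eq:p} we obtain
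\begin{equation}\label{eq:pbounds}
\|p\|_{L^2(0,\pi)}\le CN,\qquad
\Bigl\|\int_0^y(p-p_0)\Bigr\|_{C^\alpha}\le C\sum_{k\ge1}\frac Nk(k\omega)^{\alpha-1}\le C_\alpha N\omega^{\alpha-1}
\end{equation}
for $0\le\alpha<1$. Hence $\tilde n(y)$ and $x(y)$ differ from their counterparts for $n_0$ by $O(N/\omega)$.

\subsection{A scalar evolution equation}
Put $\tau=\omega t$, $E=\eps n^{-1/2}e(y,\tau)$ and $H=\eps n^{1/2}h(y,\tau)$. Since $\omega\eps^{d-1}=1/(4N)$, system \eqref{eq:general} becomes
\begin{equation}\label{eq:eh}
e_y=pe-\omega h_\tau,\qquad h_y=-ph-\omega e_\tau+f,\qquad f=-\frac1{4N}\,\partial_\tau\cN(y,e),
\end{equation}
where
\[
\cN(y,e)=\sum_{j\ge d}\gamma_j(y)e^j,\qquad \gamma_j(y)=F_j\,\eps^{j-d}\chi(x(y))\,\tilde n(y)^{\ell-(j+3)/2}.
\]
The $\pi$-periodic function $m=1+\omega^{-1}(|p|+|\frac{\mathrm d}{\mathrm dy}\chi(x(y))|)$ satisfies $\int_0^\pi m\le C$, and
\begin{equation}\label{eq:gamma}
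|\gamma_j|\le C(C\eps)^{j-d},\qquad |\gamma_j'|\le C(C\eps)^{j-d}\omega m,\qquad \|\gamma_d-\Gamma\|_{L^1(0,\pi)}=o(1).
\end{equation}
The last statement follows by dominated convergence, because the original $\chi$ is continuous almost everywhere.

For a real $2\pi$-periodic function $g(\tau)$ we write $g_k=\frac1\pi\int_0^{2\pi}g\,\ee^{-\ii k\tau}\dd\tau$. We use
\[
\|g\|_s^2=\sum_{k\ge1}k^{2s}|g_k|^2,\qquad \langle g,\tilde g\rangle=\frac1\pi\int_0^{2\pi}g\tilde g\dd\tau,\qquad (\Lambda^sg)_k=|k|^sg_k ,
\]
and the same norms for sequences. We regard $\C$ as $\R^2$, with scalar product $z\cdot z'=\Re(z\bar z')$. Complex conjugation is denoted by $\cC$.

We look for $e$ even and $h$ odd in $\tau$, both with mean zero, and set $u=e+h$. Then $e_k=\Re u_k$, the coefficients $f_k$ are purely imaginary, and \eqref{eq:eh} reads
\begin{equation}\label{eq:modes}
u_k'=-\ii k\omega\,u_k+p\,\bar u_k+f_k .
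\end{equation}
The \emph{truncated problem} consists of \eqref{eq:modes} for $1\le k\le K$, with $u_k=0$ for $k>K$. We note that
\begin{equation}\label{eq:linear}
z'=-\ii\xi z+p\bar z
\end{equation}
is equivalent to $\phi_{xx}+\xi^2n^2\phi=0$, through $\phi=n^{-1/2}\Re z$ and $\phi_x=\xi n^{1/2}\Im z$. Its monodromy matrix therefore has trace $\Delta_n(\xi)$ and determinant $1$.

\begin{lemma}\label{lem:primitive}
For $1\le k\le K$ we have $p\,\ee^{2\ii M_ky}=\eta_k+c_k+\psi_k'$, where $c_k$ is constant, $\psi_k$ is $\pi$-periodic with mean zero, and
\[
|c_k|\le\frac C{k\omega},\qquad \|\psi_k\|_{L^\infty}\le\frac{CN(1+\log k)}{k\omega},\qquad \|\psi_k\|_{L^2(0,\pi)}\le\frac{CN}{k\omega}.
\]
\end{lemma}

\begin{proof}
Write $p=p_0+\sum_{0<|j|\le K}\eta_j\ee^{-2\ii M_jy}$ with $\eta_{-j}=\bar\eta_j$ and $M_{-j}=-M_j$. The smooth function $p_0$ produces $c_k$ and contributes $O(1/(k\omega))$ to $\psi_k$. For $j\ne k$, the trigonometric polynomial $\eta_j\ee^{2\ii(M_k-M_j)y}$ has its frequencies within $CN$ of $2(k-j)\omega$, and the moduli of its coefficients add up to at most $CN/|j|$. So its primitive with mean zero is bounded by
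\[
\frac{CN}{\omega|j||k-j|}\le\frac{CN}{k\omega}\Bigl(\frac1{|j|}+\frac1{|k-j|}\Bigr).
\]
Summing the left side gives the $L^\infty$ bound. These primitives are mutually orthogonal, so the right side gives the $L^2$ bound.
\end{proof}

Let $S_k=I+\psi_k\cC$ and substitute $u_k=\ee^{-\ii M_ky}S_k\zeta_k$. Then \eqref{eq:modes} becomes
\[
S_k\zeta_k'=-\ii(k\omega-M_k)S_k\zeta_k+(\eta_k+c_k)\bar\zeta_k+p\,\ee^{2\ii M_ky}\bar\psi_k\zeta_k+\ee^{\ii M_ky}f_k .
\]
Since $|k\omega-M_k|+|\eta_k|\le CN$, this has the form
\begin{equation}\label{eq:zeta}
\begin{gathered}
\zeta_k'=-\ii(k\omega-M_k)\zeta_k+\eta_k\bar\zeta_k+R_k\zeta_k+S_k^{-1}(\ee^{\ii M_ky}f_k),\\
|R_k|\le C(N+|p|)|\psi_k|+\frac C{k\omega},
\end{gathered}
\end{equation}
with $\pi$-periodic real-linear maps $R_k(y)$. By Lemma~\ref{lem:primitive}, \eqref{eq:pbounds} and $\omega\ge N^4$,
\begin{equation}\label{eq:Rk}
\|R_k\|_{L^1(0,\pi)}\le\frac{CN^2}{k\omega}\le\frac C{kN^2}.
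\end{equation}

\subsection{The carriers}
For $k\le J$ we have $k\omega-M_k=\sigma kN$. We put
\[
\zeta_k=a_k+\frac{\ii\sigma}{2kN}\,b_k,\qquad W=(a,b)\in\R^{2J}.
\]
The first two terms on the right of \eqref{eq:zeta} contribute $(1+V_k/(2kN)^2)b_k$ to $a_k'$ and $V_ka_k$ to $b_k'$. Thus the equations for $k\le J$ become
\begin{equation}\label{eq:W}
W'=(\cA+\cR)W+G,\qquad \cA(a,b)=\bigl(b,(V_ka_k)_k\bigr),\qquad |\cR|\le\frac{C(N+|p|)}{N^2}.
\end{equation}
Here $\cR$ is $\pi$-periodic and does not couple different $k$. The components of $G$ are the real part, and $2\sigma kN$ times the imaginary part, of $S_k^{-1}(\ee^{\ii kMy}f_k)$. Let $\Pi$ be the projection onto the harmonics $J<k\le K$. When $W$ and $\|u\|_2$ are bounded we have $e_k=a_k\cos(kMy)+O(1/N)$ for $k\le J$, and therefore
\begin{equation}\label{eq:G}
|G|\le C\|u\|_2^2,\qquad G=\bigl(0,-\sigma\gamma_d\,Q(a,My)\bigr)+O(\|\Pi u\|_2)+o(1).
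\end{equation}
In this notation the envelope system is
\begin{equation}\label{eq:W0}
W'=\cA W+G_0(W),\qquad G_0(W)=\bigl(0,-\sigma\Gamma Q(a)\bigr).
\end{equation}

By (A3) we can fix $\beta\in(0,1)$ such that all Floquet exponents of $W'=\cA W$ have real part of modulus at least $4\beta$. The solution $W_*=(A,A')$ of \eqref{eq:W0} tends to the hyperbolic equilibrium $0$, so $|W_*|+|W_*'|\le C\ee^{-2\beta|y|}$. Furthermore, $\|\cR\|_{L^2(0,\pi)}\le C/N$, and the fundamental matrix on $[0,\pi]$ depends continuously on the coefficients in $L^1$. Hence, for large $N$ and all $\lambda\in[0,1]$,
\begin{equation}\label{eq:green}
\partial_y-\cA-\lambda\cR\ \text{ has a Green's matrix bounded by }\ C\ee^{-3\beta|y-y'|}.
\end{equation}

\subsection{The higher harmonics}

\begin{lemma}\label{lem:floquet}
One can fix $\nu\in(0,\beta/4]$ such that the following holds for large $N$ and $J<k\le K$. There are real-linear maps $T_k(y)$ and $B_k$ of $\C$, depending smoothly on $\theta$, such that $u_k=\ee^{-\ii k\omega y}T_kv_k$ transforms \eqref{eq:modes} into
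\[
v_k'=B_kv_k+T_k^{-1}(\ee^{\ii k\omega y}f_k).
\]
The map $T_k$ is smooth and $\pi$-periodic in $y$, the map $B_k$ is constant with trace zero, and
\begin{equation}\label{eq:TB}
|T_k^{\pm1}-I|\le C\,\frac{\log k}k,\qquad |B_k-\eta_k\cC|\le\frac\nu{4k}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Psi$ solve $\Psi'=(\eta_k\cC+R_k)\Psi$ with $\Psi(0)=I$. Given $\nu$, estimate \eqref{eq:Rk} gives $\|R_k\|_{L^1(0,\pi)}\le\nu^2/k$ for large $N$. With an absolute constant $C_0$ it follows that
\[
\sup_{[0,\pi]}|\Psi^{\pm1}-I|\le C_0\frac\nu k,\qquad |\Psi(\pi)-I-\pi\eta_k\cC|\le C_0\frac{\nu^2}k .
\]
For small $\nu$ we define $B_k=\pi^{-1}\log\Psi(\pi)$ by the power series, and $T_k=S_k\Psi\,\ee^{-yB_k}$. Then \eqref{eq:TB} follows from these bounds and Lemma~\ref{lem:primitive}; note that $k\ge2$. Up to sign, $\ee^{\pi B_k}$ is conjugate to the monodromy matrix of \eqref{eq:linear} with $\xi=k\omega$. So its determinant is $1$, and $B_k$ has trace zero.
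\end{proof}

A map with trace zero has the form $B=\ii\alpha+\eta\cC$ with $\alpha\in\R$ and $\eta\in\C$. Its norm is $|\alpha|+|\eta|$, and $B^2=|\eta|^2-\alpha^2$. Hence $B_k$ has real eigenvalues $\pm\kappa_k$ with
\begin{equation}\label{eq:kappa}
\frac{3\nu}{4k}\le\kappa_k\le|B_k|\le\frac{5\nu}{4k}\le\nu .
\end{equation}
The same holds for convex combinations of $B_k$ and $\eta_k\cC$. We write $z^\pm=\frac12(I\pm B_k/\kappa_k)z$ for the spectral components of $z$ with respect to $B_k$. They satisfy
\begin{equation}\label{eq:pm}
|z^\pm|\le2|z|,\qquad B_kz\cdot z=\kappa_k\bigl(|z^+|^2-|z^-|^2\bigr).
\end{equation}

\section{Approximation by finitely many harmonics}\label{sec:galerkin}

The unknowns are now $\theta$ and $U=(W,v)$, where $v=(v_k)_{J<k\le K}$. They determine $u$, $e$, $h$, $f$ and $G$. We join the truncated problem ($\lambda=1$) to a decoupled one ($\lambda=0$) by
\begin{equation}\label{eq:homotopy}
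\begin{aligned}
W'&=\cA W+\lambda(\cR W+G)+(1-\lambda)G_0(W),\\
v_k'&=B_kv_k+g_k,\qquad g_k=\lambda\,T_k^{-1}(\ee^{\ii k\omega y}f_k).
\end{aligned}
\end{equation}
The behavior at infinity is prescribed by the weight
\[
w(y)=\begin{cases}\ee^{\beta y},&y\le0,\\(1+y)^{-8},&y\ge0,\end{cases}
\]
which satisfies $w(y')\le C\ee^{\beta|y-y'|}w(y)$. Let $X=wH^1$ and $Y=wL^2$ be the Hilbert spaces of functions $U\colon\R\to\R^{2J}\times\C^{K-J}$ with $U/w\in H^1$ and $U/w\in L^2$, respectively.

By (A3), the linearization of \eqref{eq:envelope} at $A$ is a compact perturbation of an isomorphism $H^2\to L^2$. By (A4) it is invertible. So there is $r\in(0,1]$ such that $W_*$ is the only solution of \eqref{eq:W0} with $|W-W_*|\le rw$. We work in the open set
\[
\cU=\Bigl\{(W,v)\in X:\ \sup_y\frac{|W-W_*|}w<r,\quad \sup_y\frac{\|v\|_2}w<1\Bigr\}.
\]
On its closure we have
\begin{equation}\label{eq:boot}
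|W(y)|+\|u(y)\|_2\le Cw(y).
\end{equation}
Hence Lemma~\ref{lem:nonlinear} applies for large $N$, and
\begin{equation}\label{eq:f}
\|g\|_s\le C\|f\|_s\le C_sN^{-1}\|u\|_2\|u\|_{s+1}\qquad(s\ge0).
\end{equation}
Since $|B_k|\le\nu<\beta$, every solution of \eqref{eq:homotopy} in $\overline\cU$ satisfies
\begin{equation}\label{eq:cauchy}
v_k(y)=\int_{-\infty}^y\ee^{(y-y')B_k}g_k(y')\dd y' .
\end{equation}
Since $v_k$ is bounded, we also have
\begin{equation}\label{eq:dichotomy}
v_k^+(y)=-\int_y^\infty\ee^{\kappa_k(y-y')}g_k^+(y')\dd y',\qquad
v_k^-(y)=\int_{-\infty}^y\ee^{-\kappa_k(y-y')}g_k^-(y')\dd y' .
\end{equation}

These formulas lose a derivative, by \eqref{eq:f}. The next proposition recovers it. It uses the symmetrizer of the hyperbolic system \eqref{eq:eh}, together with a decreasing Sobolev exponent which absorbs the logarithm in \eqref{eq:TB}.

\begin{proposition}\label{prop:energy}
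Let $N$ be large. Every solution $U\in\overline\cU$ of \eqref{eq:homotopy} satisfies $\sup_y\|u(y)\|_s\le C_s$ for all $s$.
\end{proposition}

\begin{proof}
The case $s=2$ is \eqref{eq:boot}. Let $s\ge3$ be an integer and assume the claim for $s-1$. Set
\[
\hat s(y)=s+c_0\int_y^\infty w,\qquad c_0=\Bigl(\int_\R w\Bigr)^{-1},
\]
so that $s\le\hat s\le s+1$ and $\hat s'=-c_0w$. Let $\tilde u=\Lambda^{\hat s}\Pi u$, with even part $\tilde e$ and odd part $\tilde h$, and let $\tilde v_k=k^{\hat s}v_k$. Then $|\tilde u_k|$ and $|\tilde v_k|$ are comparable. With sums over $J<k\le K$, define
\[
q=\frac\lambda{4N}\,\partial_e\cN(y,e),\qquad \cL=\sum_k(\log k)|\tilde v_k|^2,\qquad \cB=\sum_kB_k\tilde v_k\cdot\tilde v_k,
\]
\[
\cE=\|\tilde v\|_0^2+\omega^{-1}\langle q\tilde e,\tilde e\rangle .
\]
For large $N$ we have $\frac12\|\tilde v\|_0^2\le\cE\le2\|\tilde v\|_0^2$.

\textit{Step 1: Three estimates.} By Lemma~\ref{lem:nonlinear} and \eqref{eq:boot},
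\begin{equation}\label{eq:paralin}
\tilde f:=\lambda\Lambda^{\hat s}\Pi f=-\Pi\,\partial_\tau(q\tilde e)+\rho,\qquad \|\rho\|_0\le C_sw\,(w+\|\tilde v\|_0).
\end{equation}
Here $\rho$ consists of the remainder in Lemma~\ref{lem:nonlinear}(b) and of the term $-\Pi\partial_\tau(q\Lambda^{\hat s}(e-\Pi e))$, which involves only the carriers of $e$ and has norm at most $C_sw^2$.

For $k\ge2$ and $|l|\ge2$ we have $\log k\le\log|l|+|k-l|\le C(1+|k-l|)\log|l|$. So Young's inequality and Lemma~\ref{lem:nonlinear}(a) give
\begin{equation}\label{eq:log}
\begin{aligned}
\sum_k(\log k)|(q\tilde e)_k||\tilde u_k|
&\le C\sum_{k,l}(1+|k-l|)|q_{k-l}|\,\sqrt{\log|l|}\,|\tilde e_l|\,\sqrt{\log k}\,|\tilde u_k|\\
&\le CN^{-1}w\cL .
\end{aligned}
\end{equation}
This constant does not depend on $s$.

For $k>J$ the function $u_k$ solves \eqref{eq:modes} with $\lambda f_k$ in place of $f_k$. Taking real parts gives
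\begin{equation}\label{eq:even}
\Pi e_y=p\,\Pi e-\omega\,\Pi h_\tau .
\end{equation}
For $k\le J$ we have $|u_k'|\le C(\omega+|\psi_k'|)|W|+C|W'|$, where $|\psi_k'|\le|p|+CN$ and $|W'|\le C(1+|p|)w$. Together with \eqref{eq:boot} this shows $|e_y|\le C\omega mw$. By \eqref{eq:gamma} we conclude that
\begin{equation}\label{eq:qy}
|q_y+2pq|\le C\omega mw .
\end{equation}

\textit{Step 2: The energy inequality.} Equation \eqref{eq:homotopy} gives
\[
\tfrac12\bigl(\|\tilde v\|_0^2\bigr)'=\hat s'\cL+\cB+\sum_kT_k^{-1}(\ee^{\ii k\omega y}\tilde f_k)\cdot T_k^{-1}(\ee^{\ii k\omega y}\tilde u_k).
\]
By \eqref{eq:TB}, \eqref{eq:paralin} and \eqref{eq:log}, the last sum differs from $\langle\tilde f,\tilde u\rangle$ by at most
\[
C\sum_k\frac{\log k}k|\tilde f_k||\tilde u_k|\le CN^{-1}w\cL+C\|\rho\|_0\|\tilde v\|_0 .
\]
Since $q\tilde e$ is even and $\tilde e_\tau$ is odd, we have $\langle\tilde f,\tilde u\rangle=\langle q\tilde e,\tilde h_\tau\rangle+\langle\rho,\tilde u\rangle$. From \eqref{eq:even} we obtain $\omega\tilde h_\tau=-\tilde e_y+p\tilde e+\hat s'(\log\Lambda)\tilde e$, and therefore
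\[
\langle q\tilde e,\tilde h_\tau\rangle=-\frac1{2\omega}\langle q\tilde e,\tilde e\rangle'
+\frac1{2\omega}\langle(q_y+2pq)\tilde e,\tilde e\rangle+\frac{\hat s'}\omega\langle q\tilde e,(\log\Lambda)\tilde e\rangle .
\]
We move the first term to the left side, and estimate the other two by \eqref{eq:qy} and \eqref{eq:log}. The result is
\[
\tfrac12\cE'\le(CN^{-1}-c_0)\,w\cL+\cB+C_smw\,\cE+C_sw^3 .
\]
We take $N\ge C/c_0$, a condition that does not involve $s$. Then
\begin{equation}\label{eq:energy}
\cE'\le2\cB+C_smw\,\cE+C_sw^3,\qquad\text{where}\quad\int_\R mw\dd y\le C .
\end{equation}

\textit{Step 3: The half-line $y\le0$.} We have $2\cB\le2\nu\|\tilde v\|_0^2\le\beta\cE$. Since $K$ is finite, $\cE=O(\ee^{2\beta y})$, so $\ee^{-\beta y}\cE\to0$ as $y\to-\infty$. Gronwall's inequality for $\ee^{-\beta y}\cE$, started at $-\infty$, gives $\cE\le C_s$ on $(-\infty,0]$.

\textit{Step 4: The half-line $y\ge0$.} By \eqref{eq:dichotomy}, \eqref{eq:f} and the induction hypothesis,
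\[
\|v^+(y)\|_{s-2}\le C\int_y^\infty\|g\|_{s-2}\dd y'\le C_s\int_y^\infty w\le C_s(1+y)^{-7}.
\]
By \eqref{eq:kappa} and \eqref{eq:pm} we have $\cB\le C\sum_kk^{2\hat s-1}|v_k^+|^2$. We split this sum at $k=(1+y)^2$ and use $2\hat s-1\le2(s-2)+5$ in the lower part. This gives
\[
\cB\le C(1+y)^{-2}\cE+C(1+y)^{10}\|v^+\|_{s-2}^2\le C(1+y)^{-2}\cE+C_s(1+y)^{-4}.
\]
All coefficients in \eqref{eq:energy} are now integrable, and Gronwall's inequality gives $\cE\le C_s$ on $[0,\infty)$. Since $\|u\|_s\le C_s(|W|+\cE^{1/2})$, the induction is complete.
\end{proof}

Next we show that solutions stay away from the boundary of $\cU$.

\begin{proposition}\label{prop:decay}
Let $N$ be large. Every solution $U\in\overline\cU$ of \eqref{eq:homotopy} satisfies, for all $s,j\ge0$,
\begin{itemize}
\item[(a)] $\|v(y)\|_s\le C_sN^{-1}w(y)^{3/2}$ and $|W(y)|\le Cw(y)^2$,
\item[(b)] $\|u(y)\|_s\le C_{s,j}(1+|y|)^{-j}$,
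\item[(c)] $\sup_y|W-W_*|/w=o(1)$.
\end{itemize}
In particular $U\in\cU$.
\end{proposition}

\begin{proof}
Interpolation and Proposition~\ref{prop:energy} give $\|u\|_s\le C_s\|u\|_2^{1/2}$. So $\|g\|_s\le C_sN^{-1}\|u\|_2^{3/2}$ by \eqref{eq:f}. For $y\le0$ the bound on $v$ in (a) now follows from \eqref{eq:cauchy}, because $|B_k|\le\beta/4$. Next, $\ee^{-\kappa_k|z|}\le C_jk^j(1+|z|)^{-j}$ by \eqref{eq:kappa}. Hence \eqref{eq:dichotomy} gives
\begin{equation}\label{eq:vconv}
\|v(y)\|_s\le\frac{C_{s,j}}N\int_\R(1+|y-y'|)^{-j}\|u(y')\|_2^{3/2}\dd y' .
\end{equation}
With $j=12$ and \eqref{eq:boot}, this is the bound on $v$ for $y\ge0$. From \eqref{eq:green} and $|G|+|G_0|\le C\|u\|_2^2$ we get
\begin{equation}\label{eq:Wconv}
|W(y)|\le C\int_\R\ee^{-3\beta|y-y'|}\|u(y')\|_2^2\dd y',
\end{equation}
which completes (a). If $\|u\|_2\le C(1+|y|)^{-j}$ for some $j\ge8$, then \eqref{eq:vconv} and \eqref{eq:Wconv} give $\|u\|_s\le C_{s,j}(1+|y|)^{-3j/2}$. Iteration proves (b).

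For (c), take any sequence of solutions with $N\to\infty$, with arbitrary admissible $\omega$, $K$, $\theta$, $\lambda$. By \eqref{eq:W} the functions $W'$ are bounded in $L^2_\loc$. By (a) and the Arzel\`a--Ascoli theorem, a subsequence of $W/w$ converges uniformly on $\R$ to a function $W_\infty/w$, and $|W_\infty-W_*|\le rw$. We have $\cR W\to0$ in $L^2_\loc$. The function $Q(a,\phi)$ is a trigonometric polynomial in $\phi$ with mean $Q(a)$, and $M\to\infty$. So \eqref{eq:G}, \eqref{eq:gamma}, (a) and the Riemann--Lebesgue lemma show that $G\to G_0(W_\infty)$ in distributions. Thus $W_\infty$ solves \eqref{eq:W0}, and $W_\infty=W_*$ by the choice of $r$. This proves (c).
\end{proof}

We now produce a solution. We use the mod 2 degree of Smale \cite{Sm,ET} in the following form. Let $\cF\colon\T^{K-J}\times\cU\to Y$ be a smooth Fredholm map of index $0$ with compact zero set. Fredholm maps are locally proper, so the zero set has an open neighborhood $\mathcal V$ on whose closure $\cF$ is proper. Regular values are dense. For regular values close enough to $0$, the parity of the number of preimages in $\mathcal V$ depends neither on the value nor on $\mathcal V$. This parity $\deg_2\cF$ vanishes if $\cF$ has no zero. It is invariant under smooth homotopies of such maps whose total zero set is compact.

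\begin{lemma}\label{lem:index}
Let $0<\kappa<\beta$. On scalar functions, $\partial_y+\kappa\colon wH^1\to wL^2$ is invertible. The map $\partial_y-\kappa\colon wH^1\to wL^2$ is injective, with range $\{g:\int_\R\ee^{-\kappa y}g\dd y=0\}$.
\end{lemma}

\begin{proof}
Neither $\ee^{\kappa y}$ nor $\ee^{-\kappa y}$ lies in $wL^2$, so both maps are injective. For $y'\le y$ we have $w(y')\le(1+y-y')^8w(y)$. By Young's inequality, $g\mapsto\int_{-\infty}^y\ee^{-\kappa(y-y')}g\dd y'$ is therefore bounded on $wL^2$, and it inverts the first map.

The functional $\int\ee^{-\kappa y}g\dd y$ is continuous on $wL^2$ and vanishes on the range of the second map. If it vanishes at $g$, then
\[
\int_{-\infty}^y\ee^{\kappa(y-y')}g\dd y'=-\int_y^\infty\ee^{\kappa(y-y')}g\dd y'
\]
is a preimage. To see that it lies in $wL^2$, use the left side for $y\le0$ and the right side for $y\ge0$. After conjugation with $w$ the kernels are bounded by $\ee^{-(\beta-\kappa)|y-y'|}$ and $\ee^{-\kappa|y-y'|}$.
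\end{proof}

\begin{proposition}\label{prop:existence}
Let $N$ be large, $\omega\ge N^4$ and $K\ge N$. Then there are $\theta\in\T^{K-J}$ and $U\in\cU$ that solve \eqref{eq:homotopy} with $\lambda=1$.
\end{proposition}

\begin{proof}
In this proof $N$, $\omega$ and $K$ are fixed, and constants may depend on them. Let $\cF_\lambda(\theta,U)\in Y$ be the difference of the two sides of \eqref{eq:homotopy}. The right side is a convergent power series in $U$ without constant term. Its coefficients are bounded in $y$ and smooth in $(\lambda,\theta)$. Since $X$ embeds in $wL^\infty$, the map $\cF$ is smooth on $[0,1]\times\T^{K-J}\times\cU$.

\textit{Step 1: The index.} The derivative of $\cF_\lambda$ in $U$ is the direct sum of $\partial_y-\cA-\lambda\cR$ and the operators $\partial_y-B_k$, plus multiplication by a bounded matrix that tends to $0$ at infinity. The multiplication is compact from $X$ to $Y$. The first block is invertible by \eqref{eq:green}. Each of the other $K-J$ blocks has index $-1$, by \eqref{eq:kappa} and Lemma~\ref{lem:index}. There are $K-J$ variables $\theta_k$, so $\cF_\lambda$ is Fredholm of index $0$.

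\textit{Step 2: Compactness.} By Proposition~\ref{prop:decay} and \eqref{eq:homotopy}, all zeros satisfy $|U|+|U'|\le Cw^{3/2}$. So any sequence of zeros has a subsequence along which $(\lambda,\theta)$ converges and $U/w$ converges in $L^2\cap L^\infty$. By the equation, $U$ then converges in $X$. The limit is a solution in $\overline\cU$, and hence lies in $\cU$. Thus the total zero set is compact, and $\deg_2\cF_1=\deg_2\cF_0$.

We next deform $B_k$ linearly into $\eta_k\cC$. Along this homotopy \eqref{eq:kappa} remains valid. So the index remains $0$, and the zero set is always $\T^{K-J}\times\{(W_*,0)\}$. Therefore $\deg_2\cF_0=\deg_2\cF_*$, where
\[
\cF_*(\theta,W,v)=\Bigl(W'-\cA W-G_0(W),\ \bigl(v_k'-\tfrac\nu k\,\ee^{\ii\theta_k}\bar v_k\bigr)_k\Bigr).
\]

\textit{Step 3: The degree.} Fix $\varphi\in C_c^\infty(\R)$ with $\varphi\ge0$ and $\varphi\neq0$, and let $\delta>0$ be small. We solve $\cF_*=(0,(\delta\varphi)_k)$. The first component gives $W=W_*$, and its linearization there is invertible by (A4). The other components are decoupled. Put $\kappa=\nu/k$, take $\theta_k\in[0,2\pi)$, and write $v_k=\ee^{\ii\theta_k/2}(z_1+\ii z_2)$ with real $z_1,z_2$. Then
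\[
z_1'-\kappa z_1=\delta\varphi\cos(\theta_k/2),\qquad z_2'+\kappa z_2=-\delta\varphi\sin(\theta_k/2).
\]
By Lemma~\ref{lem:index} there is exactly one solution, namely
\[
\theta_k=\pi,\qquad v_k(y)=\delta\int_{-\infty}^y\ee^{-\kappa(y-y')}\varphi(y')\dd y'\ge0 .
\]
At this point the derivative in $v_k$ is $\partial_y+\kappa\cC$, whose range is $\{g:\int\ee^{-\kappa y}\Im g\dd y=0\}$. The derivative in $\theta_k$ is $\ii\kappa v_k$, which lies outside that range. So the value is regular and has a single preimage, which approaches the zero set as $\delta\to0$. Hence $\deg_2\cF_*=1$, and $\cF_1$ has a zero.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Fix a large $N$ and $\omega\ge N^4$. For each $K\ge N$, Proposition~\ref{prop:existence} gives phases $\theta^K$ and a solution $u^K$ of the truncated problem. We denote the corresponding coefficients by $p^K$, $n^K$, $\gamma_j^K$. Along a diagonal subsequence, $\theta_k^K\to\theta_k$ for every $k>J$. Let $p$ be the full series \eqref{eq:p} with these phases, and let $n=n[p]$. Then $p^K\to p$ in $L^2_\loc$ and $n^K\to n$ uniformly. Also $\gamma_j^K\to\gamma_j$ almost everywhere, where $\gamma_j$ is formed with $n$ and the original $\chi$.

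By Proposition~\ref{prop:decay}(b) and \eqref{eq:modes}, the sequence $u^K$ is bounded in $H^1_\loc(\R;H^s(\T))$ for every $s$. So a subsequence converges locally uniformly in $y$, with values in every $H^s(\T)$. The limit $u=e+h$ belongs to the same spaces and satisfies the bounds of Proposition~\ref{prop:decay}(b). We can pass to the limit in the integrated form of \eqref{eq:modes} for each $k$, so $(e,h)$ solves \eqref{eq:eh}. The corresponding pair $(E,H)$ solves \eqref{eq:general}, and all its time derivatives are bounded and decay rapidly. By \eqref{eq:general} they are Lipschitz continuous.

Parts (a) and (c) of Proposition~\ref{prop:decay} show that
\[
\sup_{y,\tau}\Bigl|e^K-\sum_{k\le J}A_k(y)\cos(kMy)\cos(k\tau)\Bigr|=o(1),
\]
uniformly in $K$. This proves assertion (c). Since $A\ne0$, it also shows that $E\ne0$ for large $N$. Thus $(E,H)$ is a breather.

By \eqref{eq:green} for $k\le J$ and \eqref{eq:kappa} for $k>J$, we have $|\Delta_{n^K}(k\omega)|\ge2\cosh\frac{3\pi\nu}{4k}$ for all $k\le K$. Letting $K\to\infty$ proves (a).

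The $j$th Fourier coefficient of $p$ is $O(1/|j|)$, so $p\in H^s_\loc$ for $s<1/2$. We have
\begin{equation}\label{eq:nprime}
n'(x)=2\,p(y(x))\,n(x)^2 .
\end{equation}
For $0<s<1$ the space $H^s_\loc(\R)$ is invariant under bi-Lipschitz changes of variable and under multiplication by functions in $H^1_\loc$. Hence $n\in H^{s+1}_\loc$ for $s<1/2$. Finally, \eqref{eq:pbounds} gives $\|\tilde n-\tilde n_0\|_{C^\alpha}\le C_\alpha N\omega^{\alpha-1}$ and $\|y-y_0\|_{C^1}\le CN/\omega$. Since $\tilde n_0$ is smooth, the estimate in (b) follows. \qed

\section{Optimality}\label{sec:optimal}

\begin{proof}[Proof of Theorem~\ref{thm:optimal}]
After scaling we may assume $\int_0^Pn\dd x=\pi$. By \eqref{eq:nprime}, the function $p=\sum_j\hat p_j\ee^{-2\ii jy}$ is nonzero and $\sum_j|j||\hat p_j|^2<\infty$. The substitution $z=\ee^{-\ii\xi y}\hat z$ turns \eqref{eq:linear} into
\begin{equation}\label{eq:zhat}
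\hat z'=p\,\ee^{2\ii\xi y}\,\cC\hat z .
\end{equation}

\textit{Case 1: $\omega\notin\Z$.} The coefficient in \eqref{eq:zhat} is bounded in $L^1(0,\pi)$, and its integral over $[0,y]$ tends to $0$ as $\xi\to\infty$, uniformly for $y\in[0,\pi]$. An integration by parts shows that the fundamental matrix tends to $I$. So $\Delta_n(\xi)=2\cos\pi\xi+o(1)$ as $\xi\to\infty$. This suffices, because infinitely many odd multiples of $\omega$ keep a fixed positive distance from $\Z$.

\textit{Case 2: $\omega\in\Z$.} Since $\sum_kk|\hat p_{k\omega}|^2<\infty$, there is a sequence of odd multiples $\xi=k\omega\to\infty$ along which $\hat p_\xi=o(1/\xi)$. We work along this sequence. Write
\[
p\,\ee^{2\ii\xi y}=\hat p_\xi+\psi',\qquad \psi=\sum_{j\ne\xi}\frac{\hat p_j}{2\ii(\xi-j)}\,\ee^{2\ii(\xi-j)y}.
\]
We split sums at $|j|=\xi/2$ and use $\sum_{|j|>\xi/2}|\hat p_j|^2=o(1/\xi)$. The Cauchy--Schwarz inequality gives $\|\psi\|_{L^\infty}=o(\xi^{-1/2})$, and dominated convergence gives
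\[
\int_0^\pi\psi'\bar\psi\dd y=\frac{\ii\pi}2\sum_{j\ne\xi}\frac{|\hat p_j|^2}{\xi-j}=\frac{\ii}{2\xi}\bigl(\|p\|_{L^2(0,\pi)}^2+o(1)\bigr).
\]
As in \eqref{eq:zeta}, the substitution $\hat z=(I+\psi\cC)\zeta$ yields $\zeta'=(\psi'\bar\psi+R)\zeta$, where now $|R|\le C|\hat p_\xi|+C|\psi'||\psi|^2$. Thus $\|R\|_{L^1}=o(1/\xi)$ and $\|\psi'\bar\psi\|_{L^1}^2=o(1/\xi)$. The monodromy matrix for $\zeta$ is therefore
\[
I+\frac1{2\xi}\bigl(\ii\|p\|_{L^2(0,\pi)}^2+o(1)\bigr).
\]
For large $\xi$ its eigenvalues are not real. Since its determinant is $1$, we get $|\Delta_n(\xi)|<2$.

For the last assertion, let $\mathcal O_j$ be the set of $n\in\cM$ such that for each $\omega\in[1/j,j]$ there is an odd $k$ with $|\Delta_n(k\omega)|<2$. This set is open, because $\Delta_n(\xi)$ is continuous in $(n,\xi)$ and $[1/j,j]$ is compact. It is dense, because it contains all nonconstant smooth $n$. The set in question lies in the complement of $\bigcap_j\mathcal O_j$.
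\end{proof}

\appendix

\section{Properties of the nonlinearity}\label{app:nonlinearity}

\begin{lemma}\label{lem:nonlinear}
Let $C_1>0$, and let $N$ be large depending on $C_1$. Let $e(\tau)$ be a real trigonometric polynomial with mean zero and $\|e\|_2\le C_1$. Then $\cN=\cN(y,e)$ satisfies, with constants that may depend on $C_1$,
\begin{itemize}
\item[(a)] $\sum_{k\in\Z}(1+|k|)\,|(\partial_e\cN)_k|\le C\|e\|_2$,
\item[(b)] $\|\cN\|_s+\|\Lambda^s\cN-(\partial_e\cN)\Lambda^se\|_1\le C_s\|e\|_2\|e\|_s$ for all real $s\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\sum_k(1+|k|)|e_k|\le C\|e\|_2$, and the left side is an algebra norm. With \eqref{eq:gamma} this gives (a).

For (b), consider first the monomial $e^j$. The expression $\Lambda^s(e^j)-je^{j-1}\Lambda^se$ is a $j$-linear Fourier multiplier with symbol $|k|^s-\sum_i|k_i|^s$, where $k=k_1+\dots+k_j$. Order the frequencies so that $|k_1|\ge|k_2|\ge\dots\ge|k_j|\ge1$. Then $|k|\le j|k_1|$ and $\bigl||k|-|k_1|\bigr|\le j|k_2|$. The mean value theorem gives
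\[
|k|^s+|k|\,\Bigl||k|^s-\sum_i|k_i|^s\Bigr|\le(s+2)\,j^{s+1}|k_1|^s|k_2|\cdots|k_j| .
\]
By Young's inequality, the left side of (b) for $e^j$ is at most $C_sj^{s+2}(C\|e\|_2)^{j-1}\|e\|_s$, where $C$ is absolute. We multiply by $|\gamma_j|\le C(C\eps)^{j-d}$ and sum over $j\ge d\ge2$. The series converges as soon as $\eps$ is small in terms of $C_1$, and this condition does not involve $s$.
\end{proof}

\section{Examples}\label{app:examples}

We call a solution nondegenerate if the linearization at it is invertible. By the implicit function theorem, such solutions persist and stay nondegenerate under small perturbations of the equation. The next proof starts from an anti-continuum limit in the sense of \cite{MA}.

\begin{proof}[Proof of Proposition~\ref{prop:envelope}]
\textit{Step 1: An algebraic system.} We find $a^*\in(0,\infty)^J$ and $c_k>0$ such that $a^*$ is a nondegenerate solution of $c_ka_k=Q_k(a)$. The coefficients of $Q_k$ are nonnegative, because each is a positive multiple of the square of a mean value of a product of cosines.

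If $d$ is odd, take $J=1$. Then $Q_1(a)=c_1a^d$ with $c_1>0$, and $a^*=1$ works. If $d$ is even, take $J=2$. Since $\cos^d\phi\cos2\phi$ has positive mean, $Q_1$ contains the monomial $a_1^{d-1}a_2$ and $Q_2$ contains $a_1^d$. On $(0,\infty)^2$ the functions $c_k(a)=Q_k(a)/a_k$ are therefore positive and homogeneous of degree $d-1$, and $c_1(a)/c_2(a)\to0$ as $a_2/a_1\to0$. So this quotient is not constant, and the Jacobian $c'(a^*)$ is invertible at some $a^*$. We put $c_k=c_k(a^*)$. Then $Q'(a^*)-\diag(c_k)=\diag(a_k^*)\,c'(a^*)$ is invertible.

\textit{Step 2: Point nonlinearities.} For $L>0$ consider
\begin{equation}\label{eq:comb}
-Z_k''+(Lc_k)^2Z_k=\varrho\,Q_k(Z),\qquad \varrho=2L\sum_{j\in\Z}\delta_{j\pi},
\end{equation}
as an equation in $H^{-1}$ for $Z\in H^1(\R;\R^J)$. It is equivalent to
\[
c_kZ_k(j\pi)=\sum_{l\in\Z}\ee^{-Lc_k\pi|j-l|}\,Q_k(Z(l\pi))
\]
in $\ell^2$, and likewise for the linearizations. As $L\to\infty$, the convolution on the right tends to the identity in operator norm. The limit problem has the solution that equals $a^*$ at $j=0$ and vanishes elsewhere. It is nondegenerate by Step~1 and $Q'(0)=0$. So we can fix $L$ such that \eqref{eq:comb} has a nonzero nondegenerate solution.

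\textit{Step 3: A change of variables.} Choose a point $y_*$ at which $\Gamma$ is continuous and nonzero, and let $\sigma$ be the sign of $\Gamma(y_*)$. Let $\phi>0$ be smooth and $\pi$-periodic with $\int_0^\pi\phi^{-2}=\pi$, and let $\delta>0$. Put
\[
z(y)=\int_{y_*}^y\phi^{-2},\qquad A(y)=\delta\,\phi(y)Z(z(y)),\qquad V_k=\frac{\phi''}\phi+\frac{(Lc_k)^2}{\phi^4}.
\]
Then $-A_k''+V_kA_k=\delta\phi^{-3}(-Z_k''+(Lc_k)^2Z_k)$. So $-\partial_y^2+V_k$ is invertible, and \eqref{eq:envelope} becomes \eqref{eq:comb} with $\varrho$ replaced by the $\pi$-periodic function $\tilde\varrho$ given by
\[
\tilde\varrho(z)\dd z=\delta^{d-1}\sigma\Gamma(y)\phi(y)^{d+1}\dd y .
\]
We take $\phi$ to be a constant in $[\frac12,1]$ plus one nonnegative peak per period, located at $y_*$. Let the width of the peak tend to $0$ while $\int_0^\pi\phi^{d+1}\to\infty$, and choose $\delta$ so that $\int_0^\pi\tilde\varrho\dd z=2L$. Then $\delta\to0$. So $\tilde\varrho$ is positive on a shrinking neighborhood of $\pi\Z$, and its $L^1$ norm on the rest of a period tends to $0$. Hence multiplication by $\tilde\varrho-\varrho$ tends to $0$ in norm as a map $H^1\to H^{-1}$. For a suitable $\phi$, system \eqref{eq:envelope} therefore has a nonzero nondegenerate solution, and it lies in $H^2$. Finally we replace each $V_k$ by a uniformly close trigonometric polynomial.
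\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Smooth functions $n_0$ are dense in $\cM$. For each of them we rescale so that (A2) holds, and apply Proposition~\ref{prop:envelope} and Theorem~\ref{thm:main} with $F(E)=E^3$, $\ell=0$ and $\chi=\chi_3$. As $N\to\infty$, we have $n\to n_0$ uniformly and the amplitude tends to $0$. This proves (i). Part (ii) follows from Theorem~\ref{thm:optimal}, since a constant index has no gaps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bragg}]
Take $n_0=1$, $P=\pi$, $J=1$ and $V_1=\mu^2+\delta\cos2y$ with small $\delta\ne0$. The envelope equation is $-A''+V_1A=\frac9{64}A^3$. For $\delta=0$ it has the solution $A^0=\frac{8\sqrt2}3\mu\sech(\mu y)$, and the kernel of the linearization is spanned by the odd function $(A^0)'$. The implicit function theorem in the space of even functions gives solutions $A^\delta$, with $A^\delta\to A^0$ in $H^2$ as $\delta\to0$.

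Let $L_\delta$ be the linearization at $A^\delta$. Differentiating the equation gives $L_\delta(A^\delta)'=2\delta\sin(2y)A^\delta$. Suppose that $L_\delta\varphi_\delta=0$ and $\|\varphi_\delta\|_{L^2}=1$ along a sequence of nonzero $\delta\to0$. Then $\int\sin(2y)A^\delta\varphi_\delta\dd y=0$, and a subsequence of $\varphi_\delta$ converges to a nonzero multiple of $(A^0)'$. Hence
\[
0=\int_\R\sin(2y)\,A^0(A^0)'\dd y=-\int_\R\cos(2y)\,(A^0)^2\dd y .
\]
This is impossible, because $\sech^2$ has a positive Fourier transform. So (A3) and (A4) hold for all small $\delta\ne0$.

Theorem~\ref{thm:main} now applies for each such $\delta$, with $\eps=(4N\omega)^{-1/2}$. We let $\delta=\delta(N)$ tend to $0$ so slowly that the theorem applies and its error term still tends to $0$. This gives the formula for $E$. The formula for $n$ follows by integrating \eqref{eq:p}, since $\nu\le1$ and $N^2/\omega^2\le1/\omega$.
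\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:euler}]
Put $\mathsf p=1+E$, $\mathsf u=H$ and $n^2=\ee^{S/\varkappa}/\varkappa$. Then $\mathsf v=\varkappa n^2(1+E)^{-1/\varkappa}$, and
\[
\varkappa\bigl(1-(1+E)^{-1/\varkappa}\bigr)=E-\frac{\varkappa+1}{2\varkappa}E^2+O(E^3).
\]
So \eqref{eq:euler} has the form \eqref{eq:general} with $\ell=d=2$ and $\chi=-\frac{\varkappa+1}{2\varkappa}$. We apply Proposition~\ref{prop:envelope} and Theorem~\ref{thm:main} as in the proof of Theorem~\ref{thm:dense}. The breather is nonzero and has mean zero in time, so it is not stationary. The right sides of \eqref{eq:general} are continuous, so $E$ and $H$ are of class $C^1$.
\end{proof}

\end{document}
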